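\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Defn}[1]{{\boldmath\it\bfseries #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\CAT}{\operatorname{CAT}(0)}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\dev}{dev}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{F}
\numberwithin{equation}{section}

\title[Conjugate points of the Blaschke metric]{Conjugate points of the Blaschke metric on closed convex projective manifolds}
\author{Claude}
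\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the curvature of the Blaschke metric of a convex real projective manifold. In dimension two this curvature is nonpositive, and it is negative on closed strictly convex surfaces. We show that in every dimension $n\ge3$ there are closed hyperbolic manifolds whose hyperbolic structure can be deformed, through strictly convex projective structures, until the Blaschke metric has conjugate points. The same holds for the Vinberg metric.

We also show that for $n\geq 3$ no projectively invariant distance that varies continuously with the domain is $\CAT$ on all properly convex domains.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded convex domain. The Dirichlet problem
\begin{equation}\label{eq:LN}
\det D^2v=(-v)^{-n-2},\qquad v|_{\partial\Omega}=0
\end{equation}
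was introduced by Loewner and Nirenberg \cite{LN}. Cheng and Yau \cite{CY} proved that it has a unique negative convex solution, which is smooth in $\Omega$. The tensor $-v^{-1}D^2v$ is a complete Riemannian metric, called the \Defn{Blaschke metric}. It is the affine metric of the hyperbolic affine sphere asymptotic to the cone over $\Omega$. Projective maps between domains are isometries, so the metric descends to every convex projective manifold $\Omega/\Gamma$. When $\Omega$ is an ellipsoid it is the hyperbolic metric.

This paper concerns the sign of the sectional curvature of the Blaschke metric. Calabi \cite{Calabi} proved that its Ricci curvature is nonpositive. In dimension two the Blaschke metric is therefore nonpositively curved, and Benoist and Hulin \cite{BH14} showed that its curvature is bounded above by a negative constant exactly when the Hilbert metric of $\Omega$ is Gromov hyperbolic. In particular, every closed strictly convex projective surface comes with a canonical metric of negative curvature.

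It is natural to ask whether the same is true of closed strictly convex projective manifolds of higher dimension. Benoist \cite{Benoist} showed that they have Gromov hyperbolic fundamental group and that the geodesic flow of their Hilbert metric is Anosov. The Blaschke metric is nonpositively curved when the cone over $\Omega$ is symmetric, and its sectional curvatures tend to $-1$ at a smooth strongly convex boundary \cite{Sasaki}. Several consequences of a curvature sign, concerning the simplicial volume and the Euler characteristic, have recently been obtained for convex projective manifolds by arguments that use projective simplices instead \cite{Tamburelli,BFR}.

In the other direction, positive curvature occurs for certain non-symmetric homogeneous cones of higher dimension \cite{Tsuji}, and hence for nearby domains. Those cones have no compact quotients. To our knowledge the question has remained open for closed manifolds in every dimension $n\ge3$, and for arbitrary domains in dimension three.

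We answer it in the negative in all dimensions $n\geq3$. The examples are deformations of hyperbolic structures, and their Blaschke metrics have not only positive curvature somewhere, but conjugate points.

\subsection*{Main results}
Set $N=n+1$. A \Defn{proper cone} is a nonempty open convex cone $C\subset\R^N$ whose closure contains no line. Its projectivization $\Omega=\PP(C)$ is a \Defn{properly convex domain}. A discrete group of projective maps \Defn{divides} $\Omega$ if it preserves $\Omega$ and has compact quotient.

We write $C_j\to C$ if each compact subset of $C$ lies in $C_j$ for large $j$, and each point outside $\overline C$ lies outside $C_j$ for large $j$. For proper cones this is Hausdorff convergence of the projectivizations.

Our argument uses only the following properties of the solution to \eqref{eq:LN}.

\begin{assumption}\label{Assume-F}
To each proper cone $C\subset\R^N$ is assigned a smooth function $F_C\colon C\to\R$ with the following properties.
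\begin{enumerate}
\item The Hessian $D^2F_C$ is positive definite.
\item $F_{AC}(Ax)=F_C(x)-\log|\det A|$ for all $A\in\GL(N,\R)$.
\item If $C_j\to C$, then $F_{C_j}\to F_C$ smoothly on compact subsets of $C$.
\end{enumerate}
\end{assumption}

Under this assumption the tensor
\begin{equation}\label{eq:metric}
g_C=D^2F_C-\frac1N\,dF_C\otimes dF_C
\end{equation}
descends to a Riemannian metric $g_\Omega$ on $\Omega=\PP(C)$. Up to a constant factor, both the Blaschke metric and the Vinberg metric are of this form; see \S\ref{sec:potentials}.

We next describe the manifolds. A \Defn{wedge of order $m$} is a compact connected hyperbolic $n$-manifold with corners $W$, whose boundary is the union of two embedded totally geodesic hypersurfaces $H^0$ and $H^1$. These may be disconnected, and they are required to meet along their common nonempty boundary $V$ at the interior angle $\pi/m$. Take copies $W_j$ of $W$ for $j\in\Z/2m$, and glue $W_{j-1}$ to $W_j$ by the identity along $H^{j\bmod 2}$. The result is a closed hyperbolic manifold, which we call \Defn{$m$-dihedral}. Gromov and Thurston \cite{GT} constructed such manifolds for all $n\ge3$ and $m\geq3$; see also \cite[\S2.2]{MST} and \cite[\S1]{BV}.

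\begin{theorem}[Conjugate Point Theorem]\label{thm:main}
Suppose $n\ge3$ and that $F$ satisfies Assumption \ref{Assume-F}. There exists $m_0$ such that the following holds for every even $m\ge m_0$ and every $m$-dihedral hyperbolic manifold $M=\Hyp^n/\Gamma$. There is a continuous path of faithful representations $\rho_t\colon\Gamma\to\PGL(N,\R)$, $0\le t\le1$, such that:
\begin{enumerate}
\item $\rho_0$ is the holonomy of the hyperbolic structure;
\item each $\rho_t(\Gamma)$ divides a strictly convex domain $\Omega_t$, with quotient homeomorphic to $M$;
\item the metric $g_{\Omega_1}$ has conjugate points.
\end{enumerate}
The path $\rho_t$ does not depend on $F$.
\end{theorem}

\begin{corollary}\label{cor:main}
Suppose $n\ge3$.
\begin{enumerate}
\item There is a closed strictly convex projective $n$-manifold whose Blaschke and Vinberg metrics each have positive sectional curvature somewhere, and have geodesic flows that are not Anosov.
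\item There is a bounded strongly convex domain in $\R^n$, with real analytic boundary, whose Blaschke and Vinberg metrics have conjugate points.
\end{enumerate}
\end{corollary}

Thus the Benoist--Hulin characterization of Gromov hyperbolicity holds only in dimension two. One might hope to do better with a different canonical metric. Our second result rules this out, if the metric is to be defined on all properly convex domains.

A \Defn{natural distance} assigns to each properly convex domain $\Omega\subset\R\PP^n$ a complete distance $d_\Omega$ inducing the usual topology. We require that projective maps be isometries, and that $d_{\Omega_j}\to d_\Omega$ locally uniformly whenever $\Omega_j\to\Omega$.

\begin{theorem}[Natural Distance Theorem]\label{thm:natural}
Suppose $n\ge3$. For every natural distance there is a properly convex domain $\Omega\subset\R\PP^n$ such that $(\Omega,d_\Omega)$ is not $\CAT$.
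\end{theorem}

By Calabi's theorem, the dimensional restriction in both theorems is sharp. Note that neither theorem concerns metrics chosen by hand on a single manifold; the manifolds of Theorem \ref{thm:main} are hyperbolic. Note also that we obtain $m_0$ from a compactness argument and do not estimate it.

The proof of Theorem \ref{thm:main} involves no curvature computation. We first find one domain $\Omega_*$, with corners, that contains a non-minimizing geodesic. To see this we pull the metric back by a family of rescaled charts in which its coefficients extend continuously to infinity. This device is standard for asymptotically hyperbolic metrics of limited boundary regularity \cite{Lee,ALM}, and in convex projective geometry it goes back to Benz\'ecri \cite{Benzecri}; compare the analysis of polygons in \cite{DW}. In our setting the limiting model depends on the direction of approach. The models fit together to form a flat cone whose total angle is less than $2\pi$.

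We then realize $\Omega_*$ as a limit of divisible domains by bending $M$ along the walls that meet in $V$. Bending along disjoint hypersurfaces is due to Johnson and Millson \cite{JM}. Projective bending along walls that meet in codimension two was used by Kapovich \cite{Kapovich} and by Blayac and Viaggi \cite{BV}, and is studied in \cite{Monroe}. As in the anti-de Sitter construction of \cite{MST}, we encode the compatibility condition along $V$ by a polygon. What we need beyond these works is a family of polygons that starts at the regular one and degenerates in a prescribed way.

\subsection*{Organization}
In \S\ref{sec:potentials} we collect the basic properties of the metrics \eqref{eq:metric}. Section \ref{sec:model} treats the domain $\Omega_*$, and in \S\ref{sec:bending} we associate a convex projective structure on $M$ to each admissible polygon.

Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in \S\ref{sec:proof}. The proof uses one technical result, the construction of the polygons, which is postponed to \S\ref{sec:polygons}. Section \ref{sec:natural} contains the proof of Theorem \ref{thm:natural} and can be read on its own.

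\section{Potentials on convex cones}\label{sec:potentials}

Suppose $F$ satisfies Assumption \ref{Assume-F}. Taking $A$ to be a dilation gives $F_C(tx)=F_C(x)-N\log t$. Hence at the point $x$ we have
\[
dF_C(x)=-N,\qquad D^2F_C(x,\cdot)=-dF_C.
\]
It follows that $g_C$ is dilation invariant and nonnegative, with kernel the radial direction. It therefore defines a Riemannian metric $g_\Omega$ on $\PP(C)$, and linear isomorphisms between cones induce isometries.

There are two principal examples.

\emph{The Cheng--Yau potential.} Write $C=\{(t,t\xi):t>0,\ \xi\in\Omega\}$, let $v$ solve \eqref{eq:LN}, and set $F_C(t,t\xi)=-N\log(-tv(\xi))$. Then $g_\Omega$ is $N$ times the Blaschke metric. The first two parts of Assumption \ref{Assume-F} express the convexity of $v$ and the projective invariance of \eqref{eq:LN}. The third part says that $v$ and all its derivatives depend continuously on $\Omega$. It is proved in \cite{BH13}, from the comparison principle and interior estimates for the Monge--Amp\`ere equation.

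\emph{The Vinberg potential.} Let $C^*$ be the dual cone, and following \cite{Vinberg} set
\[
F_C(x)=\log\int_{C^*}e^{-\langle x,\xi\rangle}\,d\xi.
\]
The resulting metric is the \Defn{Vinberg metric}. Here $D^2F_C$ is the covariance of a probability density on $C^*$, and so is positive definite. The second part of Assumption \ref{Assume-F} follows from a change of variables, and the third from dominated convergence.

\begin{lemma}\label{lem:open}
Suppose $F$ satisfies Assumption \ref{Assume-F}.
\begin{enumerate}
\item Each metric $g_\Omega$ is complete.
\item If $g_\Omega$ has a geodesic that is not minimizing, then it has conjugate points.
\item If $g_\Omega$ has conjugate points and $\Omega_j\to\Omega$, then $g_{\Omega_j}$ has conjugate points for large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Benz\'ecri's theorem \cite{Benzecri}, $\PGL(N,\R)$ acts cocompactly on the space of pointed properly convex domains. Both $g_\Omega$ and the Hilbert metric are invariant and depend continuously on the pointed domain, so they are uniformly equivalent. The Hilbert metric is complete, which gives the first claim.

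Since $\Omega$ is simply connected, in the absence of conjugate points every exponential map is a diffeomorphism. Every geodesic then minimizes, which gives the second claim.

For the third, choose a compact geodesic segment with a point in its interior that is conjugate to its initial point. Its index form is negative on some field vanishing at the endpoints. Since $g_{\Omega_j}\to g_\Omega$ smoothly near the segment, the same is true of the $g_{\Omega_j}$-geodesic with the same initial data when $j$ is large.
\end{proof}

\section{A model domain}\label{sec:model}

For the remainder of the paper we assume $n\ge3$ and set $a=n/2$, so that $N=2a+1$ and $a>1$. Use coordinates $(z,y,u)\in\R\times\R^{n-2}\times\R^2$ on $\R^N$. Let
\[
\|u\|_*=\max(|u_1|,-u_2)
\]
be the gauge of the half-strip $\{|u_1|<1,\ u_2>-1\}$, and define the convex cone
\begin{equation}\label{eq:Cstar}
C_*=\Big\{z>\sqrt{|y|^2+\|u\|_*^2}\Big\}.
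\end{equation}
Set $x_1=z+u_1$, $x_2=z-u_1$, $x_3=z+u_2$, and $\underline x=\min(x_1,x_2,x_3)$. Then $z-\|u\|_*=\underline x$ and $z+\|u\|_*=x_1+x_2-\underline x$, so
\begin{equation}\label{eq:Cstar-x}
C_*=\big\{(x,y)\in(0,\infty)^3\times\R^{n-2}:\ |y|^2<\underline x\,(x_1+x_2-\underline x)\big\}.
\end{equation}
In particular $C_*$ is proper. Let $\Omega_*=\PP(C_*)$. The goal of this section is the following result.

\begin{proposition}\label{prop:model}
If $F$ satisfies Assumption \ref{Assume-F}, then $g_{\Omega_*}$ has conjugate points.
\end{proposition}

\subsection{Rescaled charts}
We work in the slice $y=0$, with logarithmic coordinates $t_i=\log x_i$. Let $e_1,e_2,e_3$ be the standard basis of $\R^3$, and write $g_{ij}(t)=g_{C_*}(\partial_{t_i},\partial_{t_j})$. Two regions of the slice are relevant:
\[
A=\{t_1\ge t_2,\ t_3\ge t_2\},\qquad B=\{t_1\ge t_2\ge t_3\}.
\]
For weights $w=(w_1,w_2,w_3)$ set $g^w_{ij}=w_i\delta_{ij}-w_iw_j/N$. Let $g^A$ be the form with weights $(a,a,1)$, and $g^B$ the form with weights $(a,1,a)$.

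\begin{lemma}\label{lem:asymptotics}
The coefficients $g_{ij}$ are bounded on $A\cup B$. Moreover:
\begin{enumerate}
\item in $A$, we have $g_{ij}\to g^A_{ij}$ as $t_3-t_2\to\infty$;
\item in $B$, we have $g_{33}\to g^B_{33}$ as $t_2-t_3\to\infty$;
\item in $B$, we have $g_{ij}\to g^B_{ij}$ as $\min(t_1-t_2,\,t_2-t_3)\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be a point of $A$, and set $\lambda=x_2/x_1$ and $\nu=x_2/x_3$. The linear chart
\[
(X,Y)\mapsto\big(x_1X_1,\,x_2X_2,\,x_3X_3,\,\sqrt{x_1x_2}\,Y\big)
\]
takes the base point $(1,1,1,0)$ to $(x,0)$, and takes $\partial_{X_i}$ at that point to $\partial_{t_i}$. By \eqref{eq:Cstar-x} it pulls $C_*$ back to the cone $\{X_i>0,\ |Y|^2<Q^A_{\lambda\nu}(X)\}$, where
\[
Q^A_{\lambda\nu}=k\,(X_1+\lambda X_2-\lambda k),\qquad k=\min(X_1/\lambda,\,X_2,\,X_3/\nu).
\]
For a point of $B$ we set $\lambda=x_2/x_1$ and $\mu=x_3/x_2$, and scale $Y$ by $\sqrt{x_1x_3}$ instead. This gives the cone defined by
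\[
Q^B_{\lambda\mu}=k\,(X_1+\lambda X_2-\lambda\mu k),\qquad k=\min\big(X_1/(\lambda\mu),\,X_2/\mu,\,X_3\big).
\]

In both cases the parameters lie in $(0,1]^2$. With the convention $X_i/0=\infty$, the functions $Q^A$ and $Q^B$ extend to positive continuous functions of the parameters in $[0,1]^2$ and of $X\in(0,\infty)^3$. They are bounded by a fixed multiple of $|X|^2$. We therefore obtain two continuous families of proper cones indexed by the closed square, all containing the base point. By Assumption \ref{Assume-F}, the coefficients $g_{ij}$ are the restrictions of continuous functions on the square. In particular they are bounded, and it remains to evaluate them on the relevant edges.

We have
\[
Q^A_{\lambda0}=X_1X_2,\qquad Q^B_{\lambda0}=X_3(X_1+\lambda X_2),\qquad Q^B_{00}=X_1X_3.
\]
Whenever $X_i$ is a factor of $Q$, multiplying $X_i$ by $e^\sigma$ and $Y$ by $e^{\sigma/2}$ is an automorphism of the cone, with determinant $e^{a\sigma}$. Whenever $X_i$ does not appear in $Q$, multiplying $X_i$ by $e^\sigma$ is an automorphism with determinant $e^\sigma$. By equivariance, the potentials of the three cones restrict on $Y=0$ to
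\begin{gather*}
-a\log X_1-a\log X_2-\log X_3+\text{const},\\
-a\log X_3+\phi(X_1,X_2),\\
-a\log X_1-\log X_2-a\log X_3+\text{const},
\end{gather*}
respectively, for some function $\phi$. Substituting in \eqref{eq:metric} at the base point gives the three limits.
\end{proof}

\subsection{A geodesic that does not minimize}

\begin{proof}[Proof of Proposition \ref{prop:model}]
The maps $y\mapsto-y$ and $x_1\leftrightarrow x_2$ are isometries of $\Omega_*$. Their common fixed set is the curve $\{y=0,\ t=\sigma e_3\}$, $\sigma\in\R$, which is therefore a geodesic. It lies in $A$ for $\sigma\ge0$ and in $B$ for $\sigma\le0$. Write $|\cdot|_A$ and $|\cdot|_B$ for the seminorms of $g^A$ and $g^B$. By the first two parts of Lemma \ref{lem:asymptotics}, the length of this geodesic between $re_3$ and $-re_3$ is
\[
r\,\big(|e_3|_A+|e_3|_B\big)+o(r)\qquad\text{as }r\to\infty.
\]

Fix $\kappa>0$. Join the same two points by the path that is linear in $t$ from $re_3$ to $\kappa re_1$, and then linear from $\kappa re_1$ to $-re_3$. The first segment lies in $A$ and the second in $B$. Parametrize each by the unit interval. At every interior parameter value, the first part of Lemma \ref{lem:asymptotics} applies on the first segment as $r\to\infty$, and the third part applies on the second. By dominated convergence the path has length $r\ell(\kappa)+o(r)$, where
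\[
\ell(\kappa)=|\kappa e_1-e_3|_A+|\kappa e_1+e_3|_B.
\]
Observe that $\ell(0)=|e_3|_A+|e_3|_B$. Since $N=2a+1$,
\[
g^A_{33}=\frac{2a}N,\qquad g^A_{13}=-\frac aN,\qquad g^B_{33}=\frac{a(a+1)}N,\qquad g^B_{13}=-\frac{a^2}N.
\]
Hence
\[
\ell'(0)=-\frac{g^A_{13}}{|e_3|_A}+\frac{g^B_{13}}{|e_3|_B}
=\sqrt{\frac aN}\left(\frac1{\sqrt2}-\frac a{\sqrt{a+1}}\right).
\]
This is negative because $a>1$. Thus $\ell(\kappa)<\ell(0)$ for small $\kappa$, and for large $r$ the geodesic is not minimizing. The result follows from Lemma \ref{lem:open}.
\end{proof}

Geometrically, the sectors $A$ and $B$ have asymptotic angles $\pi/2+\theta/2$ and $\theta$, where $\cos\theta=n/(n+2)$. Their sum is less than $\pi$ precisely when $n>2$.

\section{Bending dihedral manifolds}\label{sec:bending}

Throughout this section $M=\Hyp^n/\Gamma$ is $m$-dihedral with $m\ge8$, and
\[
\alpha=\pi/m,\qquad c=\cos\alpha,\qquad s=\sin\alpha.
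\]
We write $H_j\subset M$ for the wall along which $W_{j-1}$ is glued to $W_j$.

\begin{definition}
An \Defn{admissible polygon} is a family $p=(p_j)_{j\in\Z/2m}$ of vectors in $\R^2$ with the following properties.
\begin{enumerate}
\item We have $\det(p_j,p_{j+1})>0$, and the sectors $S_j$ spanned by $p_j$ and $p_{j+1}$ tile the plane.
\item There are constants $\tau_j>0$ such that
\begin{equation}\label{eq:admissible}
p_{j+1}-cp_j=\tau_j\,(cp_j-p_{j-1}).
\end{equation}
\end{enumerate}
\end{definition}

The regular polygon $v_j=(\cos j\alpha,\sin j\alpha)$ is admissible, with every $\tau_j=1$. Given an admissible polygon $p$, let $L\colon\R^2\to\R^2$ be the homeomorphism that takes $v_j$ to $p_j$ and is linear on each sector of the regular polygon. Define $\|u\|_p=|L^{-1}u|$. For $\beta,\beta'\ge0$ we have $\|\beta p_j+\beta'p_{j+1}\|_p^2=\beta^2+2c\beta\beta'+\beta'^2$, and therefore
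\begin{equation}\label{eq:gauge}
\cos(\alpha/2)\,(\beta+\beta')\le\|\beta p_j+\beta'p_{j+1}\|_p\le\beta+\beta'.
\end{equation}

At $p_j$, the differential of the quadratic form on $S_j$ annihilates $p_{j+1}-cp_j$, and that of the form on $S_{j-1}$ annihilates $cp_j-p_{j-1}$. By \eqref{eq:admissible} the two differentials agree. Hence $\|\cdot\|_p^2$ is $C^1$. It is piecewise convex, so it is convex, and so is $\|\cdot\|_p$.

Define $R_m>0$ by $\cosh R_m=c/\sin(\alpha/2)$, and note that $R_m\to\infty$ as $m\to\infty$. Set
\[
U_p=\Big\{(z,y,u):\ z>|y|,\ \ \|u\|_p<\tanh R_m\,\sqrt{z^2-|y|^2}\Big\}.
\]

\begin{proposition}\label{prop:bending}
For each admissible polygon $p$ there are a proper cone $C_p$ and a faithful representation $\rho_p\colon\Gamma\to\GL(N,\R)$ with the following properties.
\begin{enumerate}
\item The group $\rho_p(\Gamma)$ divides $\PP(C_p)$, with quotient homeomorphic to $M$.
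\item The representation $\rho_p$ depends continuously on $p$. If every $\tau_j=1$, it is conjugate to the hyperbolic holonomy.
\item We have $U_p\subset C_p$, and there is a concave function $r_p\colon C_p\to(0,\infty)$ such that $r_p^2=z^2-|y|^2-\|u\|_p^2$ on $U_p$.
\end{enumerate}
\end{proposition}

The proof occupies the rest of this section. Let $\mathcal L\subset\R^N$ be the future cone of the form $z^2-|y|^2-|u|^2$, and let $r$ be the square root of this form. We identify $\Hyp^n$ with $\{r=1\}$, and regard $\Gamma$ as a group of linear automorphisms of $\mathcal L$.

\subsection{The affine structure}
We put a new affine structure on $\mathcal L$, using three kinds of charts. In each case we begin with linear coordinates that differ from the standard ones by an isometry of $\Hyp^n$.
\begin{itemize}
\item Away from the cones over the lifts of the walls, we use such coordinates unchanged.
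\item Near an interior point of a lift of $H_j$, we choose coordinates $(\zeta,w)\in\R^n\times\R$ in which the wall is $\{w=0\}$ and $W_j$ lies on the side $w>0$. The chart is $(\zeta,\tau_jw)$ for $w\ge0$ and $(\zeta,w)$ for $w\le0$.
\item Near a lift of $V$, we choose coordinates $(z,y,u)$ in which this lift is $\{u=0\}$ and the wall $H_j$ leaves it in the direction $v_j$. The chart is $(z,y,Lu)$.
\end{itemize}

Two admissible coordinate systems of the second kind differ by a linear map acting only on $\zeta$. Two of the third kind differ by a linear map acting only on $(z,y)$. To compare the second kind with the third, note that the unit normal to $v_j$ is
\[
\nu_j=(v_{j+1}-cv_j)/s=(cv_j-v_{j-1})/s.
\]
Set $\xi_j=(cp_j-p_{j-1})/s$. Near the ray through $v_j$, equation \eqref{eq:admissible} gives
\[
L(\beta v_j+w\nu_j)=
\begin{cases}
\beta p_j+\tau_jw\,\xi_j,& w\ge0,\\
\beta p_j+w\,\xi_j,& w\le0.
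\end{cases}
\]
Thus all transition maps are locally linear.

The resulting affine structure is invariant under $\Gamma$ and under dilations. It has a developing map $\dev\colon\mathcal L\to\R^N$ that commutes with dilations, and a holonomy representation $\rho_p\colon\Gamma\to\GL(N,\R)$. We normalize $\dev$ to agree with one fixed chart of the third kind. The transition maps depend continuously on $p$, so $\rho_p$ does too. If every $\tau_j=1$, then $L$ is linear and we recover the standard affine structure. This proves the second part of Proposition \ref{prop:bending}.

\subsection{Convexity}
We use the following theorem of Koszul \cite{Koszul65,Koszul68}.

\emph{If a compact connected affine manifold carries a smooth closed $1$-form whose covariant derivative is positive definite, then its developing map is a diffeomorphism onto a convex open set that contains no line.}

Consider the function $\Phi=-\log r$. In a chart of the second kind $r^2$ is visibly $C^1$. In a chart of the third kind it equals $z^2-|y|^2-\|u\|_p^2$, which is also $C^1$. On the cone over each wedge, $\Phi$ is smooth up to the boundary and has positive definite Hessian, since this is true on $\mathcal L$ with its standard structure. Hence $\Phi$ is locally $C^{1,1}$, and its Hessian is almost everywhere bounded below by a continuous positive definite tensor.

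Let $X$ be the quotient of $\mathcal L$ by $\Gamma$ and the dilation by $2$. This is a compact affine manifold, and $d\Phi$ descends to it. We smooth this form as follows. Cover $X$ by finitely many charts on which $d\Phi$ has primitives $\Phi_i$. Let $\chi_i$ be a subordinate partition of unity, let $\Phi_i^\epsilon$ be the mollification of $\Phi_i$ in the $i$th chart, and set
\[
\omega=d\Phi+d\sum_i\chi_i\,(\Phi_i^\epsilon-\Phi_i).
\]
This form is closed. It is smooth because $\Phi-\Phi_i$ is locally constant, so that
\[
\Phi+\sum_i\chi_i(\Phi_i^\epsilon-\Phi_i)=\sum_i\chi_i\big(\Phi_i^\epsilon+(\Phi-\Phi_i)\big)
\]
is locally a smooth function. The covariant derivative of $\omega$ is $\sum_i\chi_iD^2\Phi_i^\epsilon$, plus terms bounded by a constant times $\max_i\|\Phi_i^\epsilon-\Phi_i\|_{C^1(\operatorname{supp}\chi_i)}$. The first sum is uniformly positive definite, and the other terms tend to zero with $\epsilon$.

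For small $\epsilon$, Koszul's theorem now shows that $\dev$ is a homeomorphism onto a convex open set $C_p$ containing no line. Since $\dev$ commutes with dilations, $C_p$ is a proper cone, and $\dev$ induces an equivariant homeomorphism $\Hyp^n\to\PP(C_p)$. This proves the first part of the proposition, and shows that $\rho_p$ is faithful, also as a projective representation.

Set $r_p=r\circ\dev^{-1}$. The function $-\log r_p$ is convex on $C_p$, so $r_p$ has convex superlevel sets. Being positive and homogeneous of degree one, $r_p$ is concave.

\subsection{The collar}
Opposite walls $H_j$ and $H_{j+m}$ join to form complete totally geodesic hypersurfaces of $M$. We call their lifts to $\Hyp^n$ \Defn{mirrors}. Two mirrors that meet do so along a lift of $V$.

\begin{lemma}\label{lem:collar}
The open $R_m$-neighborhood of a lift $E$ of $V$ meets only those mirrors that contain $E$.
\end{lemma}

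\begin{proof}
Let $P$ be the closure of a component of the complement of the mirrors. It is a convex polyhedron. Let $n_i$ be the outward unit normals of its faces, with respect to the Lorentzian form $\langle\cdot,\cdot\rangle$ that is positive on spacelike vectors.

If the mirrors of two distinct faces are disjoint, then $\langle n_i,n_j\rangle\le-1$. If they meet, they do so along a lift of $V$, and $P$ lies in one of the $2m$ sectors around that lift. The two mirrors must then be the sides of this sector, so $\langle n_i,n_j\rangle=-c$. In either case $\langle n_i,n_j\rangle\le-c$.

Suppose $P$ is one of the polyhedra adjacent to $E$, and let $n_1,n_2$ be the normals of the two faces that meet along $E$. The vector $n_0=(n_1+n_2)/(2\sin(\alpha/2))$ is a unit vector, and its hyperplane contains $E$. For every other face,
\[
\langle n_0,n_i\rangle\le-\frac c{\sin(\alpha/2)}=-\cosh R_m.
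\]
So that face is at distance at least $R_m$ from $E$. Hence $P$ contains the part of its sector that lies within distance $R_m$ of $E$. Applying this to all $2m$ sectors proves the lemma.
\end{proof}

Let $E=\{u=0\}$ be the lift of $V$ used to normalize $\dev$. The cone over its $R_m$-neighborhood is
\[
\Big\{z>|y|,\ |u|<\tanh R_m\sqrt{z^2-|y|^2}\Big\}.
\]
By Lemma \ref{lem:collar}, the map $(z,y,Lu)$ is a chart on this whole set, and so it agrees with $\dev$ there. Its image is $U_p$. This gives the third part of Proposition \ref{prop:bending} and completes the proof. \qed

\section{Conjugate points on closed manifolds}\label{sec:proof}

We now combine \S\ref{sec:model} and \S\ref{sec:bending}. The polygons we use are supplied by the following result, which is proved in \S\ref{sec:polygons}.

\begin{proposition}\label{prop:polygons}
For each even $m\ge8$ there is a continuous path of admissible polygons that starts at a polygon with every $\tau_j=1$ and ends at a polygon $p(m)$, such that
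\[
\|\cdot\|_{p(m)}\to\|\cdot\|_*
\]
uniformly on compact subsets of $\R^2$ as $m\to\infty$.
\end{proposition}

The next lemma shows that the collar of $V$ determines the limit of the whole cone.

\begin{lemma}\label{lem:limit}
Let $m_k\to\infty$ be even, and let $M_k$ be any $m_k$-dihedral hyperbolic $n$-manifold. Let $C_k$ be the cone that Proposition \ref{prop:bending} associates with $M_k$ and $p(m_k)$. Then $C_k\to C_*$.
\end{lemma}

\begin{proof}
Write $U_k$ and $r_k$ for the corresponding sets and functions, and let
\[
r_*=\big(z^2-|y|^2-\|u\|_*^2\big)^{1/2}
\]
on $\overline{C_*}$. Since $\tanh R_{m_k}\to1$, Proposition \ref{prop:polygons} shows that each compact subset of $C_*$ lies in $U_k\subset C_k$ for large $k$. It also shows that $r_k\to r_*$ on $C_*$.

Suppose some point $x\notin\overline{C_*}$ lies in $C_k$ for infinitely many $k$. Let $o=(1,0,0)$ and $x_\sigma=(1-\sigma)o+\sigma x$. This segment leaves $C_*$ at a parameter $\sigma_*<1$, and $r_*(x_{\sigma_*})=0$. For those $k$, concavity and positivity of $r_k$ give
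\[
r_k(x_\sigma)\ge(1-\sigma)\,r_k(o)=1-\sigma.
\]
Letting $k\to\infty$ with $\sigma<\sigma_*$ fixed, and then letting $\sigma\to\sigma_*$, we obtain $0\ge1-\sigma_*$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:bending} along the path of Proposition \ref{prop:polygons}. After conjugating by a fixed matrix, we obtain a continuous path $\rho_t$ starting at the hyperbolic holonomy. Each $\rho_t(\Gamma)$ divides a properly convex domain $\Omega_t$, with quotient homeomorphic to $M$. The group $\Gamma$ is Gromov hyperbolic, so $\Omega_t$ is strictly convex by \cite[Theorem 1.1]{Benoist}.

If no $m_0$ existed, there would be a sequence $M_k$ as in Lemma \ref{lem:limit} for which none of the metrics $g_{\PP(C_k)}$ has conjugate points. But $C_k\to C_*$, so this contradicts Proposition \ref{prop:model} and Lemma \ref{lem:open}.
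\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Apply Theorem \ref{thm:main} with $m$ large enough for both potentials of \S\ref{sec:potentials}. A metric with conjugate points has positive sectional curvature somewhere, and on a closed manifold its geodesic flow is not Anosov \cite{Klingenberg}. This proves the first claim.

Strongly convex domains with real analytic boundary are dense among bounded convex domains. The second claim therefore follows from Proposition \ref{prop:model} and Lemma \ref{lem:open}.
\end{proof}

\section{Admissible polygons}\label{sec:polygons}

In this section we prove Proposition \ref{prop:polygons}. Fix an even $m\ge8$, so that $s<1/2$ and $3\alpha<\pi/2$. Our polygons are symmetric about the vertical axis. The first three edges produce the half-strip. The remaining edges, which escape to infinity as $m\to\infty$, are used to close the polygon.

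\subsection{Curves and phases}
Consider continuous curves $\gamma=(f,h)\colon[0,\pi]\to\R^2$ that solve $\gamma''=-\gamma$ between consecutive multiples of $\alpha$, and whose velocity is multiplied by a factor $\tau_j>0$ at time $j\alpha$. We take
\[
\gamma(0)=(0,-1),\qquad\gamma'(0)=(1/s,0),
\]
and set $p_j=\gamma(j\alpha)$. The incoming and outgoing velocities at $p_j$ are $(cp_j-p_{j-1})/s$ and $(p_{j+1}-cp_j)/s$. Thus \eqref{eq:admissible} holds for $0<j<m$.

The quantity $\det(\gamma,\gamma')$ is piecewise constant and positive, so $\gamma$ turns monotonically about the origin. Suppose that
\begin{equation}\label{eq:closing}
f>0\text{ on }(0,\pi),\qquad f(\pi)=0,\qquad h'(\pi)=0.
\end{equation}
Then $\gamma$ sweeps out the right half-plane exactly once, and has horizontal velocity at both ends. Reflecting in the vertical axis gives an admissible polygon, with $\tau_0=\tau_m=1$.

Wherever $f>0$ and $h'>0$, define phases $\xi,\eta\in(-\pi/2,\pi/2)$ by
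\[
\tan\xi=f'/f,\qquad\tan\eta=h/h'.
\]
Between jumps we have $\xi'=-1$ and $\eta'=1$. The inequalities $f>0$ and $h'>0$ persist as long as the phases stay in this interval. A jump by $\tau$ multiplies $\tan\xi$ by $\tau$ and divides $\tan\eta$ by $\tau$. It therefore preserves
\[
I=\tan\xi\,\tan\eta.
\]
Since $\det(\gamma,\gamma')=fh'(1-I)$, we always have $I<1$.

We use the following identity twice. For $\theta,\theta_1,\theta_2\in(0,\pi/2)$, set $b=\tan\theta$, $S=\tan\theta_1+\tan\theta_2$, and $D=\tan\theta_1\tan\theta_2$. Then
\begin{equation}\label{eq:tan}
-\tan(\theta_1-\theta)\tan(\theta_2-\theta)=\frac{bS-b^2-D}{bS+1+b^2D}.
\end{equation}
For fixed $b$ and $D$, the right side is strictly increasing in $S$ and tends to $1$ as $S\to\infty$.

\subsection{Closing the curve}
Call a pair $(\tau_1,\tau_2)$ \Defn{good} if, just before time $3\alpha$,
\[
f>0,\qquad f'>0,\qquad h'>0,\qquad I\ge-\cot^23\alpha.
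\]
For $\tau_1=\tau_2=1$ we have $\tan\xi=-\tan\eta=\cot3\alpha$ at that time, so this pair is good.

\begin{lemma}\label{lem:close}
For each good pair $(\tau_1,\tau_2)$ there are factors $\tau_3,\dots,\tau_{m-1}$ for which \eqref{eq:closing} holds. They depend continuously on the pair, and all equal $1$ when $\tau_1=\tau_2=1$.
\end{lemma}

\begin{proof}
Let $T=\pi/2-\alpha$. For $\sigma\ge1$ define $\theta_1,\theta_2\in(0,\pi/2)$ by
\[
\tan\theta_1=\sigma^{-1}\tan2\alpha,\qquad\tan\theta_2=\sigma\tan2\alpha.
\]
By \eqref{eq:tan}, the map $\sigma\mapsto\tan(T-\theta_1)\tan(\theta_2-T)$ is a homeomorphism from $[1,\infty)$ onto $[-\cot^23\alpha,1)$. Choose $\sigma$ so that its image is the value of $I$ just before time $3\alpha$.

Both $\xi$ and $T-\theta_1$ lie in $(0,\pi/2)$. Hence there is a unique $\tau_3>0$ such that $\xi=T-\theta_1$ just after time $3\alpha$. Since the jump preserves $I$, we then have $\eta=\theta_2-T$.

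Make no further jump until time $3\alpha+T=(m/2+2)\alpha$, when $\xi=-\theta_1$ and $\eta=\theta_2$. At that time jump by $\sigma$, so that $\xi=-2\alpha$ and $\eta=2\alpha$. Make no jump in the remaining time $\pi/2-2\alpha$. The phases then reach $-\pi/2$ and $\pi/2$, for the first time, at time $\pi$. This gives $f>0$ on $[3\alpha,\pi)$ and $f(\pi)=h'(\pi)=0$.

On $[0,3\alpha]$ each arc of $\gamma$ consists of nonnegative combinations of its endpoints. The first coordinates of $p_1$ and $p_2$ are $1$ and $c(1+\tau_1)$, and that of $p_3$ is positive by hypothesis. So $f>0$ on $(0,3\alpha]$ as well.

All of these choices are continuous. When $\tau_1=\tau_2=1$ they give $\sigma=\tau_3=1$.
\end{proof}

\subsection{The first three edges}

\begin{proof}[Proof of Proposition \ref{prop:polygons}]
We move through good pairs in two stages, and close the curve using Lemma \ref{lem:close}.

\textbf{First stage.} Keep $\tau_1=1$ and increase $\tau_2$ from $1$ to $s^{-3}$. Just after time $2\alpha$ we have
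\[
\tan\xi=\tau_2\cot2\alpha,\qquad\tan(-\eta)=\tau_2^{-1}\cot2\alpha.
\]
In particular $\xi\ge\pi/2-2\alpha>\alpha$ and $\eta<0$, so $f$, $f'$, and $h'$ are still positive at time $3\alpha$. The value of $I$ at that time is $-\tan(\xi-\alpha)\tan(-\eta-\alpha)$. By \eqref{eq:tan} this is smallest when $\tau_2=1$. Thus every pair in this stage is good.

\textbf{Second stage.} Keep $\tau_2=s^{-3}$ and decrease $w=1+\tau_1$ from $2$ to $(1+s^4)/c^2$. From \eqref{eq:admissible},
\begin{gather*}
p_1=(1,-c),\qquad p_2=(cw,\ s^2w-1),\qquad p_3=cp_2+s^{-3}d,\\
\text{where}\quad d=cp_2-p_1=(c^2w-1,\ cs^2w).
\end{gather*}
The incoming velocity at $p_3$ is $(cs^{-3}d-s^2p_2)/s$. Throughout this stage $c^2w-1\ge s^4$ and $1<w\le2$. Just before time $3\alpha$ we therefore have
\[
f\ge c^2w>0,\qquad sf'\ge c(s-2s^2)>0,\qquad h\ge c(s^{-1}-1)>0,\qquad sh'\ge c^2s^{-1}>0.
\]
In particular $I>0$, and these pairs are good as well.

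\textbf{The limit.} Let $p(m)$ be the polygon at the end of the second stage. As $m\to\infty$, the formulas above show that $p_0=(0,-1)$, that $p_1$ and $p_2$ tend to $(1,-1)$, and that $p_3$ has first coordinate tending to $1$ and second coordinate tending to $+\infty$.

Fix $u$ with $u_1>0$. If $u_2<-u_1$, then $u\in S_0$ for large $m$, and the linear functional equal to $1$ at $p_0$ and $p_1$ converges to $-u_2$. If $u_2>-u_1$, then $u\in S_2$ for large $m$, and the linear functional equal to $1$ at $p_2$ and $p_3$ converges to $u_1$. In both cases \eqref{eq:gauge} gives $\|u\|_{p(m)}\to\|u\|_*$.

By symmetry this convergence holds on a dense subset of $\R^2$. The functions are convex, so it is uniform on compact sets.
\end{proof}

\section{Natural distances}\label{sec:natural}

In this section we prove Theorem \ref{thm:natural}. Suppose, for a contradiction, that $d$ is a natural distance for which every $(\Omega,d_\Omega)$ is $\CAT$. The obstruction comes from the product of a triangle and an $(n-2)$-simplex. It is an analogue of the short loops that obstruct nonpositive curvature of orthoscheme complexes \cite{BM}. We use repeatedly that, in a $\CAT$ space, the fixed set of a group of isometries is convex.

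\subsection{The simplex}
Identify the simplex $\PP((0,\infty)^N)$ with $\R^N/\R(1,\dots,1)$ by logarithmic coordinates. Translations are isometries, so the distance from $\xi$ to $\xi+v$ is a function $\|v\|$ of $v$ alone.

Each nontrivial translation has constant displacement, so it has an axis through every point \cite[II.6.8]{BrH}. Hence $\|kv\|=k\|v\|$ for positive integers $k$, and by continuity $\|\cdot\|$ is a norm. A $\CAT$ norm is Euclidean \cite[II.1.14]{BrH}. This one is invariant under permutations of the coordinates, which act irreducibly. After multiplying $d$ by a constant we may therefore assume
\begin{equation}\label{eq:simplex}
\|v\|^2=\sum_i v_i^2-\frac1N\Big(\sum_i v_i\Big)^2.
\end{equation}

\subsection{The prism}
Consider the $N$-dimensional cone
\[
P=\Big\{(x,y)\in(0,\infty)^3\times(0,\infty)^{n-1}:\ \textstyle\sum_i x_i=\sum_j y_j\Big\}.
\]
The group $G=\mathfrak S_3\times\mathfrak S_{n-1}$ acts on $\PP(P)$ by isometries, with a single fixed point $o$. The fixed set of $\mathfrak S_{n-1}$ is the triangle on which all the $y_j$ are equal. On it we use the coordinates $t_i=\log x_i$, so that $o$ is $t=0$.

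For a positive integer $r$, let $b_i$ be the point $t=-re_i$. The group $G$ permutes $b_1,b_2,b_3$. Set
\[
R(r)=d(o,b_i),\qquad D(r)=d(b_i,b_j)\quad(i\ne j).
\]

\begin{lemma}\label{lem:prism}
As $r\to\infty$,
\[
D(r)\le\sqrt2\,r+o(r),\qquad R(r)=\sqrt{\frac n{n+1}}\;r+o(r).
\]
\end{lemma}

\begin{proof}
Consider a point $t$ of the triangle at which $x_1$ is the largest coordinate, and set $\lambda_i=x_i/(x_1+x_2+x_3)$. Use $(x_2,x_3,y)$ as coordinates on the span of $P$, and rescale each so that the point becomes $(1,\dots,1)$. The cone becomes
\[
P_\lambda=\big\{(X_2,X_3,Y)\in(0,\infty)^N:\ \lambda_2X_2+\lambda_3X_3<\overline Y\big\},
\]
where $\overline Y$ is the mean of the $Y_j$. If $v_1=0$, the point $t+v$ becomes the point with $X_i=e^{v_i}$ and every $Y_j$ equal to $\lambda_1+\lambda_2e^{v_2}+\lambda_3e^{v_3}$.

These cones and points depend continuously on $(\lambda_2,\lambda_3)$ in the compact set
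\[
\Lambda=\{\lambda_2,\lambda_3\ge0,\ \lambda_2+\lambda_3\le2/3\}.
\]
Hence, for fixed $v$, the distance $d(t,t+v)$ is the restriction of a continuous function $\delta_v$ on $\Lambda$. The cone at $(0,0)$ is the orthant, so $\delta_v(0,0)=\|v\|$.

Join $b_3$ to $b_2$ by the $r$ steps $v=e_3-e_2$, through the points $t=(0,-j,j-r)$. At such a point $(\lambda_2,\lambda_3)$ is close to $(0,0)$ when both $j$ and $r-j$ are large, and $\delta_v$ is bounded on $\Lambda$. Since $\|e_3-e_2\|=\sqrt2$, the first estimate follows.

The line $t_1=t_2$ in the triangle is the fixed set of a subgroup of $G$. It is convex, so distances along it add. Thus $R(r)$ is the sum of the lengths of the $r$ steps $v=-e_3$ from $o$ to $b_3$, and these lengths converge to $\delta_{-e_3}(1/2,0)$. By \eqref{eq:simplex}, it suffices to show that this limit equals $\delta_{-e_3}(0,0)=\|e_3\|$.

For $0<\lambda_2\le1/2$, the cone $P_\lambda$ with $\lambda_3=0$ is linearly isomorphic to
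\[
P'=\big\{(x_1,x_2,X_3,Y)\in(0,\infty)^{N+1}:\ x_1+x_2=\overline Y\big\}.
\]
Its base point corresponds to $(1-\lambda_2,\lambda_2,1,\dots,1)$. Let $\phi$ be the automorphism of $P'$ that multiplies $X_3$ by $e^{-1}$. Then $\delta_{-e_3}(\lambda_2,0)$ is the displacement of $\phi$ at this point.

Let $\Sigma\subset\PP(P')$ be the fixed set of $\mathfrak S_{n-1}$. The displacement of $\phi$ is invariant under scaling $X_3$ and under exchanging $x_1$ with $x_2$. Its values on $\Sigma$ are therefore the numbers $\delta_{-e_3}(\lambda_2,0)$ with $0<\lambda_2\le1/2$, and so it is bounded on $\Sigma$. It is also a convex function.

Now $\Sigma$ is a complete $\CAT$ space homeomorphic to a plane, so its geodesics extend to lines \cite[II.5.8, II.5.12]{BrH}. A bounded convex function on such a space is constant. Letting $\lambda_2\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:natural}]
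In a complete $\CAT$ space, the function $E(z)=\sum_{i=1}^3d(z,b_i)^2$ has a unique minimizer $z_0$, and it satisfies the variance inequality
\[
E(z)\ge E(z_0)+3\,d(z,z_0)^2;
\]
see \cite[\S4]{Sturm}. The minimizer is fixed by $G$, so $z_0=o$. Taking $z=b_1$ gives $2D(r)^2\ge6R(r)^2$. Dividing by $r^2$ and using Lemma \ref{lem:prism}, we find
\[
2\ge\frac{3n}{n+1}.
\]
This says that $n\le2$, a contradiction.
\end{proof}

\end{document}
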